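\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{rems}[prop]{Remarks}
\newtheorem{example}[prop]{Example}
\newtheorem{lab}[prop]{}

\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb{A}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\scrB}{{\mathscr{B}}}
\newcommand{\scrC}{{\mathscr{C}}}
\newcommand{\scrE}{{\mathscr{E}}}
\newcommand{\scrL}{{\mathscr{L}}}
\DeclareMathOperator{\conv}{conv}
\newcommand{\bil}[2]{\langle{#1},{#2}\rangle}
\newcommand{\sa}{semi-algebraic}

\begin{document}

\title[Convex hulls of surfaces]
{Convex hulls of surfaces need new cones\\ in every dimension from five on}
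\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge5$ we construct a compact piece of a rational surface
in $\R^n$ whose convex hull cannot be obtained, by products, affine
sections and projections, from positive semidefinite cones of any size
together with closed convex \sa\ sets of dimension less than~$n$. The
same holds if the lower-dimensional sets are taken from an arbitrary
o-minimal structure. Thus the Helton--Nie conjecture fails anew in
each of these dimensions. We deduce that, among compact real
varieties, only those of dimension at most one have all their convex
hulls represented by semidefinite cones and tame cones of bounded
dimension. We then show that already in $\R^6$ no finite list of \sa\
cones, and no class of such cones of bounded complexity, suffices
together with the semidefinite cones to represent all convex \sa\
sets.
\end{abstract}

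\maketitle

%===================================================================%

\section*{Introduction}

Let $S\subset\R^n$ be a compact \sa\ set, and let $K$ be its convex
hull. In conic optimization one tries to write
$$K\>=\>\pi\bigl(L\cap(C_1\times\cdots\times C_r)\bigr),$$
where $\pi$ is an affine map, $L$ is an affine subspace, and the $C_j$
are convex cones from a stock that one knows how to handle. Such a
formula is called a lift of $K$ over these cones \cite{gpt}. The most
important stock consists of the cones of positive semidefinite (psd)
matrices, and the sets with a lift over it are the spectrahedral
shadows. In practice a few further cones of small dimension are added,
such as the exponential cone; see \cite{btn}, \cite{lybv}.

Nemirovski \cite{ne} asked whether every convex \sa\ set is a
spectrahedral shadow, and Helton and Nie \cite{hn} conjectured that
this is so. Scheiderer confirmed it for convex hulls of compact curves
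of genus one \cite{s1}, and later for convex hulls of all
one-dimensional compact \sa\ sets and for all convex \sa\ sets in the
plane \cite{s2}. He then disproved the general conjecture \cite{s3},
with examples starting in dimension~$14$. Further counterexamples
include sets of separable states \cite{fa2} and copositive cones
\cite{bkt}, \cite{ni}.

These results leave open how far the conjecture is from the truth. It
could be that a few basic counterexamples generate all the others, so
that a slightly larger stock would do. Failing this, all
counterexamples might at least be generated by those of some fixed
dimension. The second possibility is a convex relative of Hilbert's
thirteenth problem. Lower bounds for the size of the factors in a lift
are known from the work of Fawzi \cite{fa1}, Averkov \cite{av} and
Saunderson \cite{sa}. They rest on neighborliness, a property that
large psd cones have, and so they give no information once all psd
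cones are in the stock.

We show that neither possibility occurs. For every $n\ge5$ we write
down a piece of a rational surface in $\R^n$ such that every lift of
its convex hull has a factor which is not a psd cone and has dimension
at least $n+1$. This is our main result (Theorem \ref{main}). The
bound is optimal, since the cone over the convex hull itself has
dimension $n+1$. The factors are assumed to be definable in an
o-minimal structure, which allows for all \sa\ cones as well as for
exponential, power and entropy cones. As an application, convex hulls
of compact real varieties obey a sharp dichotomy between curves and
everything else (Sect.~3). In Sect.~4 we study the six-dimensional
examples, which depend on a rational parameter. We prove that any
finite list of \sa\ cones, of whatever dimension, helps with only
finitely many values of this parameter (Theorem \ref{six}).

Like the arguments in \cite{s3} and \cite{fa2}, the proof turns a lift
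into a decomposition of a family of nonnegative functions, and then
magnifies the decomposition near a point. Fractional exponents appear
in the limit, as they do in \cite{bkt}. Here we magnify along a
boundary curve of the surface. The family is chosen in such a way that
\emph{all} possible summands in the limit can be listed, whether they
are squares or not. The construction does not reach below dimension
five, and we do not decide the Helton--Nie conjecture in dimensions
three and four.

%-------------------------------------------------------------------%

\section{Lifts of convex sets and nonnegative kernels}

We fix the terminology and recall how a lift gives a decomposition of
nonnegative affine functions.

\begin{lab}\label{omin}
Fix an o-minimal expansion of the field $\R$. \emph{Definable} means
definable in this structure, with parameters. Every \sa\ set is
definable, and the reader may take the two words to be synonymous.
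Another admissible choice is the real exponential field \cite{wi}. We
use the following facts, see \cite{vdd}.
\begin{itemize}
\item[(1)]
A definable family of nonempty sets has a definable choice function.
\item[(2)]
A bounded definable function on an open interval has limits at both
ends. If the function depends definably on parameters, so do the
limits.
\item[(3)]
A definable function on an interval is $C^1$ outside a finite set, and
it has only finitely many isolated zeros.
\end{itemize}
\end{lab}

\begin{lab}\label{lifts}
By a \emph{cone} we mean a closed convex cone in a finite-dimensional
real vector space. Its dimension is that of its linear span. A convex
set $K\subset\R^n$ has a \emph{lift} over a class of cones if
$$K\>=\>\pi\bigl(L\cap(C_1\times\cdots\times C_r)\bigr)$$
for an affine map $\pi$, an affine subspace $L$ and members
$C_1,\dots,C_r$ of the class, the \emph{factors} of the lift.
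Repetitions are allowed, and there is no bound on~$r$.

The sets with a lift over a given class are stable under affine images
and sections, and under finite products and intersections. A closed
convex set of dimension $m$ is an affine section of a cone of
dimension $m+1$, and this cone is definable if the set is. So anything
that can be built by these operations from closed convex sets of
dimension $<n$ has a lift over cones of dimension $\le n$.
\end{lab}

\begin{lab}\label{rank}
A \emph{kernel} is a function $\theta\colon X\times Y\to\R$. Its
\emph{rank} is the dimension of the space spanned by the functions
$\theta(\cdot,\eta)$, $\eta\in Y$. The rank is $\le m$ if and only if
all determinants $\det(\theta(\xi_i,\eta_j))$ of size $m+1$ vanish.
This condition is preserved under pointwise limits.
\end{lab}

The next lemma is the definable version of one half of the
factorization theorem of Gouveia, Parrilo and Thomas \cite{gpt}. The
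passage to faces is as in \cite{sa}. The dual $F^*$ of a face $F$ is
taken in the dual space of the span of~$F$.

\begin{lem}\label{factor}
Let $K\ne\varnothing$ have a lift with definable factors
$C_1,\dots,C_r$, and put $C_0=[0,\infty)$. Let $\varphi\colon X\to K$
be a definable map, and let $(f_\eta)_{\eta\in Y}$ be a definable
family of affine functions that are nonnegative on $K$. Then there are
faces $F_j$ of $C_j$ and definable maps $A_j\colon X\to F_j$,
$B_j\colon Y\to F_j^*$ such that
$$f_\eta(\varphi(\xi))\>=\>\sum_{j=0}^r\theta_j(\xi,\eta),\qquad
\theta_j(\xi,\eta):=\bil{A_j(\xi)}{B_j(\eta)}.$$
Each $\theta_j$ is nonnegative and has rank $\le\dim(C_j)$. If $C_j$
is a psd cone, in particular if $j=0$, then $\theta_j$ is a finite sum
of squares of definable kernels of finite rank.
\end{lem}

\begin{proof}
Write $K=\pi(L\cap C)$ with $C=C_1\times\cdots\times C_r$, and let $F$
be the smallest face of $C$ that contains $L\cap C$. Then
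$F=F_1\times\cdots\times F_r$ with faces $F_j$ of $C_j$, and $L$ meets
the relative interior of $F$. The $F_j$ are linear sections of the
$C_j$, so they are definable. By conic duality under Slater's
condition (\cite{btn}, Lecture~2), there are $B\in F^*$ and $c\ge0$,
depending on $\eta$, such that $f_\eta(\pi(a))=c+\bil aB$ for all
$a\in L\cap F$. Choose $B=(B_1,\dots,B_r)$ and $B_0=c$ definably in
$\eta$. Choose $(A_1,\dots,A_r)\in L\cap F$ above $\varphi(\xi)$,
definably in $\xi$, and put $F_0=C_0$, $A_0=1$. This gives the
identity.

A face of a psd cone is isomorphic to a psd cone, and hence self-dual.
For psd matrices $A$, $B$ the trace of $AB$ is the sum of the squares
of the entries of $A^{1/2}B^{1/2}$. This proves the last assertion.
\end{proof}

%-------------------------------------------------------------------%

\section{Convex hulls that have no lift over smaller cones}

\begin{lab}\label{dfnk}
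Fix an integer $k\ge2$ and a rational number $0\le\alpha<1$. Put
$$Q(d,s)\>=\>d\,(d-s)(d-2s)\cdots\bigl(d-(k-1)s\bigr),$$
and define binary forms $c_1,\dots,c_{2k}$ by
$$Q(x-y,s)^2\>=\>y^{2k}+\sum_{j=1}^{2k}c_j(x,s)\,y^{2k-j}.$$
Let $\varphi\colon\R\times[0,\infty)\to\R^n$ be the \sa\ map
$$\varphi(x,s)\>=\>\begin{cases}
(c_1,\dots,c_{2k},\,x)&\text{if }\alpha=0\quad(n=2k+1),\\
(c_1,\dots,c_{2k},\,xs^\alpha,\,s^\alpha)&\text{if }\alpha>0\quad
(n=2k+2).\end{cases}$$
Let $D$ be any compact \sa\ neighborhood of the origin in the half
plane $\R\times[0,\infty)$, for example $[-1,1]\times[0,1]$. We put
$$K_{k,\alpha}\>:=\>\conv\varphi(D)\>\subset\>\R^n.$$
This is a compact convex \sa\ set. The choice of $D$ plays no role in
what follows.
\end{lab}

This section is devoted to the proof of:

\begin{thm}\label{main}
Every lift of $K_{k,\alpha}\subset\R^n$ over definable cones has a
factor which is not a psd cone and has dimension at least $n+1$.
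\end{thm}

\begin{rems}\label{remsmain}
\hfil
\smallskip

1.\
Every $n\ge5$ occurs. Take $k=\lfloor\frac{n-1}2\rfloor$, with
$\alpha=0$ for odd $n$ and $\alpha=\frac12$ for even~$n$.
\smallskip

2.\
The proof only uses that $K_{k,\alpha}$ contains $\varphi(D)$ and
satisfies the linear inequalities of Lemma \ref{ppsd} below. So the
theorem holds for every convex set with these two properties.
\end{rems}

\begin{lab}
Let $H=\R\times(0,\infty)$. For $d\in\R$, $s\ge0$ and $t>0$ put
\begin{equation}\label{dfnp}
p(d,s,t)\>:=\>Q(d,s)^2+d\,s^\alpha\,t^{2k-1-\alpha}+t^{2k},
\end{equation}
with $s^0=1$. This function is homogeneous of degree $2k$. By the
definition of $\varphi$, there is a \sa\ family of affine functions
$f_\eta$ on $\R^n$, indexed by $\eta=(y,t)\in H$, for which
$$f_\eta(\varphi(x,s))\>=\>p(x-y,s,t).$$
\end{lab}

\begin{lem}\label{ppsd}
We have $p\ge0$. Hence every $f_\eta$ is nonnegative on
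$K_{k,\alpha}$.
\end{lem}

\begin{proof}
We may assume $d<0$. The number $\beta=\frac{k\alpha}{1+\alpha}$
satisfies $0\le\beta\le k-1$, so
$$|Q(d,s)|\>\ge\>|d|\,(|d|+s)^{k-1}\>\ge\>|d|^{k-\beta}s^\beta\>=\>
\bigl(|d|s^\alpha\bigr)^{k/(1+\alpha)}.$$
With $\gamma=\frac{1+\alpha}{2k}$ this gives
$|d|s^\alpha t^{2k-1-\alpha}\le(Q^2)^\gamma(t^{2k})^{1-\gamma}\le
Q^2+t^{2k}$.
\end{proof}

The kernel $p(x-y,s,t)$ is homogeneous and invariant under horizontal
translations. The summands provided by Lemma \ref{factor} need not
have either property. The first step is to restore both.

\begin{lab}\label{blowup}
Let $w\in\{k,2k\}$, and let $\theta$ be a definable kernel of finite
rank on $D\times H$ with
$$\bigl|\theta\bigl((x,s),(y,t)\bigr)\bigr|\>\le\>
p(x-y,s,t)^{w/(2k)}.$$
For $\xi,\eta\in H$ put
\begin{equation}\label{limits}
\begin{aligned}
\theta'(\xi,\eta)&\>=\>\lim_{\epsilon\to0+}\epsilon^{-w}\,
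\theta(\epsilon\xi,\epsilon\eta),\\
\theta''(\xi,\eta)&\>=\>\lim_{z\to\infty}\theta'\bigl(\xi+(z,0),\,
\eta+(z,0)\bigr).
\end{aligned}
\end{equation}
Note that $\epsilon\xi\in D$ for small $\epsilon$. The expressions
under the limit signs obey the same bound as $\theta$. By
\ref{omin}(2), both limits exist and are definable. By \ref{rank}, the
rank does not increase.

The kernel $\theta'$ is homogeneous of degree $w$. So is $\theta''$,
since replacing $z$ by $\lambda z$, for $\lambda>0$, does not change
the second limit. Moreover $\theta''$ is invariant under simultaneous
horizontal translation of $\xi$ and $\eta$. Therefore
$$\theta''\bigl((x,s),(y,t)\bigr)\>=\>q(x-y,s,t),$$
where $q$ is definable, homogeneous of degree $w$, and satisfies
$|q|\le p^{w/(2k)}$. We call $q$ the \emph{limit form} of $\theta$. It
is determined by $q(d,s):=q(d,s,1)$. Likewise we write
$p(d,s)=p(d,s,1)=Q^2+ds^\alpha+1$.
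\end{lab}

\begin{lab}\label{ringe}
Let $\scrE$ be the ring of functions on $(0,\infty)$ with the linear
basis $s^\lambda(\log s)^m$, where $\lambda\in\R$ and $m\ge0$ is an
integer. The numbers $\lambda$ that occur in $f\in\scrE$ are the
\emph{exponents} of $f$. A look at the dominant terms for $s\to0$ and
$s\to\infty$ shows the following. If $f$ is bounded near $0$ and is
$O(s^\beta)$ at infinity, then its exponents lie in $[0,\beta]$. In
particular $f=0$ if $\beta<0$. If $f$ is bounded at both ends, then it
is constant.
\end{lab}

\begin{lem}\label{exppol}
In the situation of \ref{blowup}, $q(d,s)$ is a polynomial in $d$ of
degree $\le w$, with coefficients in $\scrE$.
\end{lem}

\begin{proof}
We use the classical argument for Levi-Civita's functional equation.
Let $f$ be a definable function on the group $(\R,+)$ or
$((0,\infty),\cdot)$ whose translates span a space $U$ of finite
dimension. The points where some element of $U$ fails to be $C^1$ form
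a finite set, by \ref{omin}(3). This set is translation invariant,
hence empty. Let $u$ be the additive coordinate on the group. Then $U$
is stable under $\frac d{du}$, so it is the solution space of a linear
differential equation with constant coefficients. A nonreal
characteristic root would put a function $e^{au}\cos(bu)$ with $b\ne0$
into $U$, contradicting \ref{omin}(3). So $f$ is a linear combination
of functions $u^me^{\lambda u}$ with real~$\lambda$.

Since $\theta''$ has finite rank, this applies to $d\mapsto q(d,s,t)$
for fixed $s$ and $t$. This function is $O(|d|^w)$ for
$d\to\pm\infty$, and so
$q(d,s,t)=\sum_{i=0}^wq_i(s,t)\,d^i$. Each $q_i(s,t)$ is a linear
combination of $q(0,s,t),\dots,q(w,s,t)$ with constant coefficients.
Hence it is a definable kernel of finite rank in $s$ and $t$, and it
is homogeneous of degree $w-i$. So the functions
$s\mapsto q_i(s/t,1)=t^{i-w}q_i(s,t)$, for $t>0$, span a space of
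finite dimension. The first paragraph gives $q_i(s,1)\in\scrE$.
\end{proof}

The second step is to list all elements of $\scrE[d]$ that lie
between $0$ and $p$. It is based on the following observation.

\begin{lem}\label{interpol}
Let $v=\sum_{j<k}v_j(s)\,d^j\in\scrE[d]$ have coefficients that are
bounded near $s=0$. Assume that for $s\to\infty$ there are points
$d_i(s)=is+o(s)$ with $v(d_i(s),s)=O(s^\beta)$, for $i=0,\dots,k-1$.
Then $v_j=O(s^{\beta-j})$ at infinity, and $v_j=0$ for $j>\beta$.
\end{lem}

\begin{proof}
The polynomial $z\mapsto v(zs,s)$ has degree $<k$ and coefficients
$s^jv_j(s)$. It is $O(s^\beta)$ at $k$ points that converge to
$0,1,\dots,k-1$. By Lagrange interpolation its coefficients are
$O(s^\beta)$. The last assertion follows from \ref{ringe}.
\end{proof}

\begin{prop}\label{rigid}
Let $g$, $q\in\scrE[d]$.
\begin{itemize}
\item[(a)]
If $g(d,s)^2\le p(d,s)$ on $H$, then $g=aQ+b$ with $a,b\in\R$.
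\item[(b)]
If $0\le q(d,s)\le p(d,s)$ on $H$, then
\begin{equation}\label{normal}
q\>=\>aQ^2+bQ+c+d\cdot\ell(s)
\end{equation}
with $a,b,c\in\R$, where $\ell\in\scrE$ has its exponents in
$[0,\alpha]$. If $\ell\ne0$ then $a>0$.
\end{itemize}
\end{prop}

\begin{proof}
The degrees of $g$ and $q$ in $d$ are at most $k$ and $2k$,
respectively. The coefficient of $d^k$ in $g$ and the coefficient of
$d^{2k}$ in $q$ have absolute value $\le1$, so they are constants. All
coefficients of $g$ and $q$ are bounded near $s=0$, since $p(d,s)$ is
bounded on $[0,1]\times(0,1]$. This boundedness is inherited by the
quotient and the remainder in a division by the monic polynomial $Q$.
Put $\beta=\frac{1+\alpha}2$, and note that $\beta<1$. On the lines
where $Q$ vanishes we have
\begin{equation}\label{lines}
p(is,s)\>=\>1+is^{2\beta}\qquad(i=0,\dots,k-1).
\end{equation}

(a)
Write $g=aQ+v$ with $\deg(v)<k$. By \eqref{lines} we have
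$v(is,s)=O(s^\beta)$ at infinity. So $v$ does not involve $d$, by
Lemma \ref{interpol}. Now $|v|=|g(0,s)|\le1$, and hence $v$ is
constant.

(b)
Write $q=aQ^2+uQ+v$ with $a\ge0$ and $\deg(u)$, $\deg(v)<k$. By
\eqref{lines} we have $v(is,s)=O(s^{2\beta})$. Lemma \ref{interpol}
gives $v=c(s)+d\,\ell(s)$ with $\ell=O(s^\alpha)$ at infinity. So the
exponents of $\ell$ lie in $[0,\alpha]$. The function $c(s)=q(0,s)$
takes values in $[0,1]$ and is therefore constant.

Next consider the points $d_i=is+s^{\beta+1-k}$, for $0\le i<k$ and
$s\to\infty$. There $|Q|$ has the exact order $s^\beta$, while $p$,
$q$ and $v$ are $O(s^{2\beta})$. It follows that
$u(d_i,s)=O(s^\beta)$. So $u$ does not involve $d$, again by Lemma
\ref{interpol}. At the point $d=s^{1-k}$, the value of $|Q|$ tends to
$(k-1)!$, while $p$, $q$ and $v$ stay bounded. Hence $u$ is bounded at
infinity, and so it is a constant~$b$. This proves \eqref{normal}.

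Assume $a=0$. Since $1+\alpha<k$, we have $s^{-k}q(zs,s)\to b\,Q(z,1)$
for $s\to\infty$ and every $z\in\R$. The polynomial $Q(z,1)$ changes
sign, so $b=0$. Then $c+d\,\ell(s)\ge0$ for all $d$, which forces
$\ell=0$.
\end{proof}

Since $1$, $d$, $Q$ and $Q^2$ have different degrees in $d$, the
function $\ell=\ell_q$ in \eqref{normal} is determined by $q$, and it
depends additively on $q$. Part (a) shows that $\ell_{g^2}=0$, whereas
$\ell_p=s^\alpha$. We say that $q$ is \emph{essential} if $\alpha$ is
an exponent of $\ell_q$.

\begin{lem}\label{essential}
Let $q(d,s,t)$ be homogeneous of degree $2k$, such that $q(d,s,1)$ is
as in Proposition \ref{rigid}(b) and is essential. Then the kernel
$q(x-y,s,t)$ on $H\times H$ has rank $\ge n+1$. Its rank is also at
least the number of exponents of $\ell_q$.
\end{lem}

\begin{proof}
Let $V$ be the space spanned by the functions
$(x,s)\mapsto q(x-y,s,t)$, for $(y,t)\in H$. We may assume
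$\dim(V)<\infty$. The space $V$ is stable under translations of $x$
and, by homogeneity, under dilations of $(x,s)$. So it is stable under
$\partial_x$ and under $E=x\partial_x+s\partial_s$. It contains
$$q(x,s,1)\>=\>aQ(x,s)^2+bQ(x,s)+c+\sum_\lambda xs^\lambda
h_\lambda(\log s),$$
where $\lambda$ runs through the exponents of $\ell_q$, the
$h_\lambda$ are nonzero polynomials, and $a>0$. The summands lie in
the generalized eigenspaces of $E$ for the distinct eigenvalues $2k$,
$k$, $0$ and $1+\lambda$. Hence each summand lies in $V$. The operator
$E-1-\lambda$ replaces $h_\lambda$ by its derivative. So
$xs^\lambda\in V$ for every exponent $\lambda$, which proves the
second assertion.

The space $V$ contains the derivatives $\partial_x^i(Q^2)$ for
$0\le i\le2k$. These are nonzero forms of degrees $2k,\dots,1,0$. If
$\alpha>0$, then $V$ also contains $xs^\alpha$ and $s^\alpha$, whose
degrees are not integers, and so $\dim(V)\ge2k+3$. If $\alpha=0$, then
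$V$ contains $x$, while $\partial_x^{2k-1}(Q^2)$ is a nonzero multiple
of $2x-(k-1)s$. So $\dim(V)\ge2k+2$ in this case.
\end{proof}

\begin{lab}\label{endproof}
We can now prove Theorem \ref{main}. Given a lift of $K_{k,\alpha}$
with definable factors $C_1,\dots,C_r$, Lemmas \ref{factor} and
\ref{ppsd} give a decomposition
$$p(x-y,s,t)\>=\>\sum_{j=0}^r\theta_j\bigl((x,s),(y,t)\bigr)$$
on $D\times H$, with $0\le\theta_j\le p$. Let $q_j$ be the limit form
of $\theta_j$, for $w=2k$. Then $q_j\ge0$ and $\sum_jq_j=p$. By Lemma
\ref{exppol}, Proposition \ref{rigid}(b) applies to each $q_j$, and we
get $\sum_j\ell_{q_j}=s^\alpha$. So some $q_j$ is essential. Fix such
an index~$j$.

Suppose that $C_j$ is a psd cone. Then $\theta_j$ is a sum of squares
of definable kernels of finite rank, each bounded in absolute value by
$p^{1/2}$. Let $g_1,\dots,g_m$ be their limit forms, for $w=k$. We
have $q_j=g_1^2+\cdots+g_m^2$. Lemma \ref{exppol} and Proposition
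\ref{rigid}(a) give $\ell_{q_j}=0$, a contradiction. So $C_j$ is not a
psd cone, and in particular $j\ne0$. Finally, $\dim(C_j)$ is at least
the rank of $\theta_j$, hence at least the rank of $\theta_j''$. The
latter is $\ge n+1$ by Lemma \ref{essential}.
\qed
\end{lab}

%-------------------------------------------------------------------%

\section{Application: Convex hulls of real varieties}

We first restate the theorem in terms of a hierarchy. Let $\scrL_n$ be
the class of all convex sets, in spaces of any dimension, that have a
lift over psd cones and \sa\ cones of dimension $\le n+1$. It contains
all closed convex \sa\ sets of dimension $\le n$. By \cite{s2},
$\scrL_2$ is the class of spectrahedral shadows.

\begin{cor}
All the inclusions $\scrL_4\subset\scrL_5\subset\scrL_6\subset\cdots$
are strict.
\end{cor}

\begin{proof}
For $n\ge5$, the set $K_{k,\alpha}\subset\R^n$ from Remark
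\ref{remsmain}.1 lies in $\scrL_n$ but not in $\scrL_{n-1}$.
\end{proof}

\begin{example}
Take $k=2$ and $\alpha=0$, and use the parameters $u=x$, $v=x-s$. Up
to a linear change of coordinates, and for a suitable $D$, the set
$K_{2,0}$ is the convex hull of
$$\Bigl\{\bigl(u,\ v,\ u^2+4uv+v^2,\ uv(u+v),\ u^2v^2\bigr)\colon
-1\le v\le u\le1\Bigr\},$$
the graph of a polynomial map over a triangle. The inequalities of
Lemma \ref{ppsd} read
$$(u-y)^2(v-y)^2+t^3(u-y)+t^4\>\ge\>0\qquad(u\ge v,\ t>0).$$
This set has no lift over psd cones, exponential cones and power
cones, nor over these together with any \sa\ cones of dimension
$\le5$.
\end{example}

For convex hulls of compact varieties, the case of curves treated in
\cite{s1} and \cite{s2} turns out to be the only one in which cones of
bounded dimension can complete the psd cones:

\begin{cor}\label{dicho}
Let $V$ be an affine $\R$-variety for which $V(\R)$ is compact. The
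following are equivalent:
\begin{itemize}
\item[(i)]
$\dim V(\R)\le1$;
\item[(ii)]
for every closed embedding of $V$ into an affine space, the convex
hull of $V(\R)$ is a spectrahedral shadow;
\item[(iii)]
there is an integer $m$ such that, for every such embedding, the
convex hull of $V(\R)$ has a lift over psd cones and definable cones
of dimension $\le m$.
\end{itemize}
\end{cor}

\begin{proof}
The implication (i) $\Rightarrow$ (ii) is the theorem of \cite{s2}
quoted in the introduction, and (ii) $\Rightarrow$ (iii) is trivial.
Let $\dim V(\R)\ge2$, and embed $V$ into some affine space. The image
of $V(\R)$ under a suitable coordinate projection to $\R^2$ has an
interior point. So there are $x,z\in\R[V]$ for which
$(x,z)(V(\R))$ is a neighborhood of the origin. The image $D$ of
$V(\R)$ under $(x,z^2)$ is then as required in \ref{dfnk}. Given $m$,
choose $k\ge2$ with $2k+1\ge m$, and take $\alpha=0$. Append the
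components of $\varphi(x,z^2)$ to the coordinates of the embedding.
The new convex hull projects onto $K_{k,0}$, so by Theorem \ref{main}
it has no lift as in (iii).
\end{proof}

\begin{example}
Let $V$ be the sphere $x^2+y^2+z^2=1$, and let $\alpha=0$. Then
$(x,y,z)\mapsto(y,z,\varphi(x,z^2))$ is a closed embedding of $V$ into
$\A^{2k+3}$. Every lift of the resulting convex hull over definable
cones has a factor of dimension $\ge2k+2$ which is not a psd cone.
For $k=2$ this is a nonsingular compact rational surface in $\R^7$.
\end{example}

%-------------------------------------------------------------------%

\section{Dimension six: The dependence on the exponent}

Theorem \ref{main} does not exclude that a single cone of large
dimension, added to the psd cones, represents all convex \sa\ subsets
of a given $\R^n$. We now show that this fails for $n=6$, and hence
for all $n\ge6$. In this section all sets and maps are \sa.

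\begin{lab}\label{bounded}
A class of \sa\ sets is called \emph{bounded} if there is an integer
$N$ such that each member lies in some $\R^m$ with $m\le N$, and is a
boolean combination of at most $N$ polynomial inequalities of degree
$\le N$. There is no restriction on the coefficients. Finite classes
are bounded, and so are \sa\ families. We need three facts.
\begin{itemize}
\item[(1)]
Sets that are defined from members of a bounded class by first order
formulas of bounded length, with arbitrary real parameters, form a
bounded class. This is quantifier elimination.
\item[(2)]
The Hausdorff limits of sequences of compact members of a bounded
class form a bounded class (\cite{br}, see also \cite{ls}).
\item[(3)]
A \sa\ function on $(0,1)$ that does not vanish identically near $0$
is asymptotic there to $c\epsilon^\lambda$, with $c\ne0$ and
$\lambda\in\Q$. We call $\lambda$ its \emph{order}. Functions whose
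graphs form a bounded class have only finitely many different orders.
Indeed, they satisfy polynomial equations of bounded degree, and the
order is read off from a slope of the Newton polygon.
\end{itemize}
\end{lab}

\begin{thm}\label{six}
Let $\scrC$ be a bounded class of cones. There are only finitely many
rational numbers $0<\alpha<1$ for which $K_{2,\alpha}\subset\R^6$ has
a lift over psd cones, members of $\scrC$, and \sa\ cones of dimension
$\le6$.
\end{thm}

The maps $A_j$, $B_j$ of Lemma \ref{factor} have no bounded
complexity, and neither has the number of factors. What we can control
is the complexity of a single cone during the passage to the limit.

\begin{dfn}
A \emph{model} of a kernel $\theta$ on $X\times H$ is a cone
$F\subset\R^m$ for which there are \sa\ maps $A\colon X\to F$ and
$B\colon H\to F^*\subset\R^m$ with
$\theta(\xi,\eta)=\bil{A(\xi)}{B(\eta)}$.
\end{dfn}

\begin{lem}\label{limitmodel}
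For every bounded class $\scrB$ of cones there is a bounded class
$\scrB'$ with the following property. If a kernel $\theta$ as in
\ref{blowup} has a model in $\scrB$, then $\theta''$ has a model in
$\scrB'$.
\end{lem}

\begin{proof}
Each of the two steps in \eqref{limits} has the form
$$\tilde\theta(\xi,\eta)\>=\>\lim_{\epsilon\to0+}\mu(\epsilon)\,
\theta(g_\epsilon\xi,g_\epsilon\eta),$$
with $\mu(\epsilon)>0$ and with a \sa\ family of maps
$g_\epsilon\colon H\to H$. So it suffices to treat one such step. Let
$F\subset\R^m$, $A$, $B$ be a model of $\theta$ with its maps, and put
$B_\epsilon(\eta)=B(g_\epsilon\eta)$. For $\eta_1,\dots,\eta_l\in H$
consider the function
$$\epsilon\>\mapsto\>\bigl\|B_\epsilon(\eta_1)\wedge\cdots\wedge
B_\epsilon(\eta_l)\bigr\|.$$
Let $l\le m$ be maximal such that one of these functions does not
vanish identically near~$0$. We may assume $l\ge1$, since otherwise
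$\tilde\theta=0$. By \ref{bounded}(3) we can fix
$\eta_1,\dots,\eta_l$ for which the order of this function is minimal.

Let $\eta\in H$. By the maximality of $l$ we have
$$B_\epsilon(\eta)\>=\>\sum_{i=1}^lb_i(\eta,\epsilon)\,
B_\epsilon(\eta_i)$$
for all small $\epsilon$, with unique coefficients. By Cramer's rule
and the minimality of the order, the vector $b(\eta,\epsilon)\in\R^l$
stays bounded for $\epsilon\to0$. So it has a limit $\tilde B(\eta)$,
which is \sa\ in $\eta$.

Let $T_\epsilon\colon\R^m\to\R^l$ be the linear map
$a\mapsto(\bil a{B_\epsilon(\eta_i)})_i$, and let $F_\epsilon$ be the
closure of $T_\epsilon(F)$. For small $\epsilon$ we have
\begin{equation}\label{transfer}
\bil{T_\epsilon a}{b(\eta,\epsilon)}\>=\>\bil a{B_\epsilon(\eta)}
\qquad(a\in\R^m),
\end{equation}
and hence $b(\eta,\epsilon)\in F_\epsilon^*$. Along a suitable
sequence $\epsilon\to0$, the intersections of the $F_\epsilon$ with
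the closed unit ball converge in the Hausdorff metric. The limit is
the intersection of the ball with a cone $\tilde F$. By
\ref{bounded}(1) and (2), $\tilde F$ lies in a bounded class that
depends only on $\scrB$. We have $\tilde B(\eta)\in\tilde F^*$ for all
$\eta$. The vectors $\mu(\epsilon)\,T_\epsilon A(g_\epsilon\xi)\in
F_\epsilon$ converge to
$$\tilde A(\xi)\>:=\>\bigl(\tilde\theta(\xi,\eta_1),\dots,
\tilde\theta(\xi,\eta_l)\bigr),$$
so $\tilde A(\xi)\in\tilde F$. Passing to the limit in
\eqref{transfer}, with $a=\mu(\epsilon)A(g_\epsilon\xi)$, we get
$\tilde\theta=\bil{\tilde A}{\tilde B}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{six}]
Assume that $K_{2,\alpha}$ has a lift as in the theorem. We will
construct a function of order $\alpha$ whose graph lies in a bounded
class depending only on $\scrC$. The theorem then follows from
\ref{bounded}(3).

Apply \ref{endproof} in the \sa\ setting. It gives a summand
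$\theta_j$ with an essential limit form $q$. The corresponding factor
is not a psd cone and has dimension $\ge7$, so it belongs to $\scrC$.
The faces of members of $\scrC$ are linear sections, so they form a
bounded class. By Lemma \ref{limitmodel}, the kernel $q(x-y,s,t)$ has
a model $F\subset\R^m$, with maps $A$ and $B$, in a bounded class that
depends only on $\scrC$.

The function $\ell_q$ is \sa. It involves no logarithms, since
otherwise the span of its multiplicative translates would contain both
$s^\lambda$ and $s^\lambda\log s$ for some $\lambda$. Let
$\Lambda\subset(0,1)$ be the set of its nonzero exponents. Then
$\alpha\in\Lambda$, and $|\Lambda|\le m$ by Lemma \ref{essential}.
From \eqref{normal} we get
\begin{equation}\label{qs}
q(-y,s,t)\>=\>h(y,s,t)+\sum_{\lambda\in\Lambda}e_\lambda\,s^\lambda\,
y\,t^{3-\lambda},
\end{equation}
where $h$ is a form of degree four and the $e_\lambda$ are nonzero
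real numbers.

Let $W$ be the space of all functions
$$f(y,t)\>=\>\sum_{i+j\le4}f_{ij}\,y^it^j+\sum_{\lambda\in\Lambda}
f_\lambda\,y\,t^{3-\lambda}$$
on $H$, where $i,j\ge0$ are integers. We use the $15+|\Lambda|$
coefficients as coordinates. The pairs $(f,a)\in W\times\R^m$ with
$f=\bil a{B(\cdot)}$ form a linear subspace. Hence the set
$$G\>:=\>\bigl\{f\in W\colon f=\bil a{B(\cdot)}\text{ for some }
a\in F\bigr\}$$
is a projection of a linear section of $W\times F$, and so it lies in
a bounded class. It is stable under positive scalars and consists of
nonnegative functions. It contains the function \eqref{qs} for every
$s>0$, as we see by taking $a=A(0,s)$. For $0<s<1$ put
$$\psi(s)\>:=\>\sup\bigl\{|f_\alpha|\colon f\in G,\ |f_{ij}|\le
s^{4-i-j}\text{ for all }i,j\bigr\}.$$

A fixed positive multiple of \eqref{qs} takes part in this supremum.
So $\psi(s)\ge c\,s^\alpha$ with a constant $c>0$. Conversely, let $f$
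take part in the supremum, and put $\tilde f(y,t)=s^{-4}f(sy,st)$.
Then $|\tilde f_{ij}|\le1$ and $\tilde f_\lambda=s^{-\lambda}
f_\lambda$. From $\tilde f(\pm1,t)\ge0$ we get
$$\Bigl|\sum_{\lambda\in\Lambda}\tilde f_\lambda\,t^{3-\lambda}\Bigr|
\>\le\>15\qquad(0<t\le1).$$
The functions $t^{3-\lambda}$ are linearly independent, so
$|\tilde f_\alpha|\le c'$ with a constant $c'$ that depends only on
$\Lambda$. Altogether $c\,s^\alpha\le\psi(s)\le c's^\alpha$. So $\psi$
has order $\alpha$, and by \ref{bounded}(1) its graph lies in a
bounded class that depends only on $\scrC$.
\end{proof}

\begin{cor}
No finite list of \sa\ cones, together with all psd cones, gives lifts
of all compact convex \sa\ subsets of $\R^6$. There is an infinite
sequence of such sets in which no member has a lift over psd cones and
the cones over the preceding members.
\end{cor}

\begin{proof}
A finite class is bounded, which gives the first assertion. For the
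second, choose the sets $K_{2,\alpha}$ one after the other, using
Theorem \ref{six}.
\end{proof}

\begin{rems}
\hfil
\smallskip

1.\
Theorem \ref{six} does not extend to arbitrary definable families of
cones. Indeed, for fixed $D$, the cones over the sets $K_{2,\alpha}$
all belong to one family that is definable in the real exponential
field.
\smallskip

2.\
We do not know whether Theorem \ref{six} has an analogue in $\R^5$,
where our construction has no parameter. Nor do we know whether
Theorem \ref{main} remains true for lifts over arbitrary cones of
smaller dimension. Definability is used for the existence of the
limits \eqref{limits} and in Lemma \ref{exppol}.
\end{rems}

%===================================================================%

\end{document}
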